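\documentclass[fleqn,reqno,11pt,a4paper]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\Can}{\mathscr{C}}
\newcommand{\Lop}{\mathscr{L}}
\newcommand{\Pop}{\mathscr{P}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\dd}{\;\mathrm{d}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

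\title[Fractal singular sets for uniformly convex integrals]{A data-driven construction of singular minimisers -- fractal singular sets for uniformly convex integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Vector-valued minimisers of $\int F(Du)\dd x$, with $F$ smooth and uniformly convex with bounded Hessian, are smooth outside a closed set of Hausdorff dimension less than $d-2$, where $d$ is the number of variables. In the known examples this set has dimension at most $d-3$. We close the gap. For all $d\geq 3$ and $0<s<d-2$ we construct such an integrand and a Lipschitz minimiser whose singular set is a Cantor set of dimension $s$. Hence the classical bound is optimal, and singularities in three dimensions need not be isolated. As in data-driven mechanics, we start without a constitutive law and keep only the linear differential constraints on strain and stress. We use that the product of these fields is a divergence to make the set of their values monotone, and then fit a smooth convex law to this data set.
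\end{abstract}

\maketitle

\section{Introduction}

This article determines how large the singular set of a minimiser of a regular variational integral can be. A map $u\colon\Omega\to\R^m$ on an open set $\Omega\subset\R^d$ has a \emph{strain} $\xi$ and, in equilibrium, carries a \emph{stress} $\sigma$. Both fields take values in $\R^{m\times d}$ and obey the linear \emph{differential constraints}
\begin{equation}\label{eq:constraints}
 \xi=Du,\qquad \Div\sigma=0.
\end{equation}
They are coupled by a \emph{constitutive law}
\begin{equation}\label{eq:law}
 \sigma=DF(\xi).
\end{equation}
We call $F\colon\R^{m\times d}\to\R$ a \emph{regular integrand} if $F\in C^\infty$ and there are $0<\lambda_1\leq\lambda_2$ with
\begin{equation}\label{eq:regular}
 \lambda_1|\zeta|^2\leq D^2F(\xi)[\zeta,\zeta]\leq\lambda_2|\zeta|^2,\qquad \xi,\zeta\in\R^{m\times d}.
\end{equation}
For such $F$, a map $u\in W^1_2(\Omega;\R^m)$ solves \eqref{eq:constraints}--\eqref{eq:law} if and only if it is the unique minimiser of $\int_\Omega F(Du)\dd x$ with its boundary values. The \emph{singular set} $\Sing u$ consists of the points near which $u$ is not $C^1$. By Schauder theory, $u$ is smooth elsewhere.

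\subsection{The Classical Theory -- Partial Regularity and Singular Minimisers.}

The singular set is empty if $m=1$, by \textsc{De Giorgi} and \textsc{Nash}, and if $d=2$, by \textsc{Morrey}. In all other cases one relies on the partial regularity theory of \textsc{Morrey} \cite{Morrey} and \textsc{Giusti} \& \textsc{Miranda} \cite{GM}. Minimisers belong locally to $W^2_p$ for some $p>2$ depending on $F$, and this leads to
\begin{equation}\label{eq:classical}
 \dim_{\mathcal H}\Sing u<d-2,\qquad d\geq3,
\end{equation}
see \cite{Giaquinta}. The first singular minimiser of a regular integrand is due to \textsc{Ne\v{c}as} \cite{Necas} and lives in high dimension. \textsc{\v{S}ver\'ak} \& \textsc{Yan} \cite{SY1,SY2} gave examples for all $d\geq3$, including non-Lipschitz ones, and \textsc{Mooney} \& \textsc{Savin} \cite{MS} reached $d=3$, $m=2$. All these maps are homogeneous and have a single singular point. Adding dummy variables yields singular sets of dimension $d-3$.

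Whether \eqref{eq:classical} is optimal, and whether singular points are isolated for $d=3$, are long-standing questions. We refer to \cite{Giaquinta,Mingione} for discussions of the size and structure of singular sets. To our knowledge no example beyond dimension $d-3$ was available. The state of the art is also reviewed in the recent papers \cite{GT,BS}, which construct singular minimisers of polyconvex and of Hessian-dependent integrals. Large singular sets are known for other classes of problems, namely for linear systems with merely measurable coefficients \cite{Soucek,JMS} and for non-autonomous integrands that are not uniformly elliptic \cite{FMM}.

\subsection{A Data-Driven Point of View.}

Data-driven mechanics \cite{KO,CMO} retains \eqref{eq:constraints} and replaces \eqref{eq:law} by a set of strain-stress pairs. Our starting point is the treatment of viscous fluids in this framework by \textsc{Lienstromberg, Schiffer} \& \textsc{Schubert} \cite{LSS}. Their analysis rests on the fact that, under the differential constraints, the product of strain and stress is a null Lagrangian. This gives them coercivity, and the same product, centred at a data point, shows that for monotone data the data-driven solutions are the solutions of the differential equation.

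We use this idea in the opposite direction. We construct fields that satisfy \eqref{eq:constraints} and are singular on a Cantor set, and we regard their values as data. The task is to make the centred product
\begin{equation}\label{eq:pairing}
 \sigma(x)\cdot\bigl(\xi(x)-\xi(y)\bigr)
\end{equation}
positive, up to an energy difference, so that a convex law can be fitted afterwards. No theorem of \cite{LSS} is needed for this. Choosing the map first and the integrand second is also the strategy of \cite{SY1,SY2,MS}, where homogeneity and symmetry reduce the inequalities to explicit computations. The use of a null Lagrangian to generate a stress is taken from \cite{SY1}.

\subsection{Mathematical Approach and Main Results.}

\begin{theorem}\label{thm:main}
Let $d\geq3$ and $0<s<d-2$. There exist $m\in\N$, a regular integrand $F\colon\R^{m\times d}\to\R$ and a Lipschitz minimiser $u\colon B_1\subset\R^d\to\R^m$ of $\int F(Du)\dd x$ such that $\Sing u$ is a compact self-similar Cantor set with
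\[
 0<\mathcal H^s(\Sing u)<\infty.
\]
\end{theorem}

Together with \eqref{eq:classical} and \cite{SY1}, this shows that the dimensions of non-empty singular sets fill exactly the interval $[0,d-2)$. The target dimension $m$ depends on $d$ and $s$, and $F$ is smooth but not claimed to be analytic.

The minimiser is a sum of rescaled copies of two compactly supported blocks, one copy of each for every piece of the Cantor set. The proof has three ingredients.

\begin{itemize}
\item \textbf{Transport of the deficit} (Proposition \ref{prop:transport}): For compactly supported fields and $y=x+h$, the product \eqref{eq:pairing} has integral zero in $x$. Positivity in one region thus forces a deficit in another. We carry the deficit along rays to distance $R$, where its density is $R^{-d}$. Compared with a block of size $R$, the small block varies $R$ times faster, which costs a factor $R^2$, and about $R^s$ small blocks contribute. The large block absorbs the total $R^{s+2-d}$ when $s<d-2$ and $R$ is large.

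\item \textbf{Smooth branching} (Proposition \ref{prop:label}): Only finitely many components are available, so they have to be reused. Different copies then produce data that agree in one region and separate in the next. For a smooth law this is a failure of unique continuation. We obtain it from an example of \textsc{Pli\'s}, which we convert into a uniformly convex system.

\item \textbf{Fitting a law} (Theorem \ref{thm:fit}): A compact data set comes from a regular integrand if it satisfies a strict convexity inequality and has smooth convex models locally.
\end{itemize}

\subsection{Outline of the Paper}
Section \ref{sec:setting} contains notation, two results from the literature and the geometry of the Cantor set. Section \ref{sec:fit} treats the fitting problem abstractly. The two blocks are built in Section \ref{sec:blocks} and assembled in Section \ref{sec:data}. In Section \ref{sec:consistency} we prove Theorem \ref{thm:main} and draw some consequences.

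\section{Analytic and Geometric Setting}\label{sec:setting}

Throughout, $d\geq3$ and $0<s<d-2$ are fixed. We write $B_t$ for the open ball of radius $t$ about $0$. A dot denotes the Euclidean product of vectors or matrices, and the divergence acts on rows.

\subsection{Null Lagrangians and Auxiliary Results}

By a \emph{null Lagrangian} we mean a linear combination $Q$ of $2\times2$ minors on $\R^{k\times d}$. It is a quadratic form, and $\Div DQ(Dw)=0$ in distributions for every Lipschitz map $w$.

\begin{lemma}[Finsler's lemma]\label{lem:finsler}
If a quadratic form $q$ on a finite-dimensional Euclidean space is positive definite on the kernel of a linear map $\Lop$, then $q+M|\Lop\,\cdot\,|^2$ is positive definite for large $M$.
\end{lemma}

\begin{proof}
Otherwise there are unit vectors $\zeta_j$ with $q(\zeta_j)+j|\Lop\zeta_j|^2\leq0$. A limit point $\zeta$ satisfies $\Lop\zeta=0$ and $q(\zeta)\leq0$, a contradiction.
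\end{proof}

We use the following two theorems.

\begin{theorem}[{Pli\'s \cite{Plis}, see also \cite[Section 13.6]{Hormander}}]\label{thm:plis}
There are a linear elliptic differential operator $\Pop_0$ of order four on $\R^3$ with complex $C^\infty$ coefficients and a function $\phi\in C_c^\infty(\R^3;\mathbb C)$, $\phi\not\equiv0$, such that $\Pop_0\phi=0$.
\end{theorem}

\begin{theorem}[Reznick \cite{Reznick}]\label{thm:reznick}
Let $f$ be a real homogeneous polynomial that is positive on $\R^d\setminus\{0\}$. Then $|y|^{2l}f(y)$ is a sum of squares of homogeneous polynomials for some $l\in\N$.
\end{theorem}

\subsection{The Cantor Set}

Write $x=(x_1,x')\in\R\times\R^{d-1}$. Let $N\geq2$ and $r=N^{-1/s}$. Since $s<d-1$, we can fix $N$ so large that there are points $p_1,\dots,p_N\in\overline B_{1/2}\cap\{x_1=0\}$ at mutual distance at least $100r$. In particular $r\leq1/100$. Put $S_i(x)=p_i+rx$.

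For a word $\bi=i_1\dots i_k$ in the letters $1,\dots,N$ we set $|\bi|=k$ and $S_\bi=S_{i_1}\circ\dots\circ S_{i_k}$. The empty word gives the identity. The \emph{parent} of $\bi$ is $\bi^-=i_1\dots i_{k-1}$. The Cantor set
\[
 \Can=\bigcap_{k\geq0}\ \bigcup_{|\bi|=k}S_\bi(\overline B_2)
\]
satisfies $0<\mathcal H^s(\Can)<\infty$, because $Nr^s=1$ and the balls $S_i(\overline B_2)$ are disjoint \cite{Hutchinson}. With $\varrho(x)=\min_i|S_i^{-1}(x)|$ we define
\[
 P=\{|x|\leq2,\ \varrho(x)\geq2\},\qquad U=\{|x|<3,\ \varrho(x)>\tfrac32\},\qquad \Gamma=\{|x'|<4+|x_1|\}.
\]
The open set $U$ contains all points at distance less than $r/2$ from the compact set $P$. The sets $S_\bi(P)$ have disjoint interiors, and
\begin{equation}\label{eq:tiling}
 S_\bi(\overline B_2)\setminus\Can=\bigcup_{\bk}S_{\bi\bk}(P).
\end{equation}
The definitions also give
\begin{equation}\label{eq:nested}
 S_i(\overline B_3)\subset B_1,\qquad S_i(\Gamma)\subset\Gamma,\qquad \varrho(S_i(a))=|a|\quad\text{for }|a|\leq3.
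\end{equation}

\begin{lemma}\label{lem:geometry}
Let $a\in U$, let $\bi\neq\bj$ be words and let $b=S_\bj^{-1}(S_\bi(a))$.
\begin{enumerate}[label=(\roman*)]
\item If neither word is a prefix of the other, then $b\notin\Gamma$.
\item If $\bj$ is a prefix of $\bi$, then $|b|<1$. If in addition $\bj\neq\bi^-$, then $\varrho(b)<1$.
\item If $\bj=\bi\bk$, then $|b|>\max\{\frac32,\frac12r^{1-|\bk|}\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{(i)} After removing a common prefix we have $\bi=i\bi'$ and $\bj=j\bj'$ with $i\neq j$. The map $S_j^{-1}S_i$ is a translation of length at least $100$ parallel to $\{x_1=0\}$, and $S_{\bi'}(a)\in B_3$. Hence $S_{\bj'}(b)=S_j^{-1}S_iS_{\bi'}(a)\notin\Gamma$, and $b\notin\Gamma$ by \eqref{eq:nested}.

\noindent\textbf{(ii)} This follows from \eqref{eq:nested}.

\noindent\textbf{(iii)} Write $\bk=k\bk'$. Then $|b|=r^{-|\bk'|}|S_k^{-1}(a)-S_{\bk'}(0)|$, where $|S_k^{-1}(a)|>\frac32$ and $|S_{\bk'}(0)|<1$. This gives $|b|>\frac32$ if $\bk'$ is empty, and $|b|>\frac12r^{-|\bk'|}\geq50$ otherwise.
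\end{proof}

\section{Fitting a Law to Data -- Local Models and Convex Extension}\label{sec:fit}

Let $Y$ be a finite-dimensional Euclidean space. A \emph{data point} is a triple $z=(\xi,\sigma,e)\in Y\times Y\times\R$ of strain, stress and energy. The \emph{gap} between two data points is
\[
 E(z,z')=e'-e-\sigma\cdot(\xi'-\xi).
\]
The arguments of this section are of a known type, cf. \cite{Ghomi,MS}. We include them because our data set is not a manifold.

\subsection{Local Models}

\begin{lemma}\label{lem:local}
Let $a\mapsto z(a)=(\xi(a),\sigma(a),e(a))$ be smooth near $a_0\in\R^d$, and suppose that $E(z(a),z(b))\geq c|b-a|^2$ for some $c>0$ and all $a,b$ near $a_0$. Then there are smooth maps $\pi$ and $G$, defined near $\xi(a_0)$, such that $D^2G(\xi(a_0))$ is positive definite and
\[
 \pi(\xi(a))=a,\qquad G(\xi(a))=e(a),\qquad DG(\xi(a))=\sigma(a)\qquad\text{for $a$ near $a_0$}.
\]
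\end{lemma}

\begin{proof}
The function $b\mapsto E(z(a),z(b))$ has a minimum at $a$, so $\partial_he=\sigma\cdot\partial_h\xi$ for $h\in\R^d$. Adding the inequalities for $(a,b)$ and $(b,a)$ and letting $b\to a$ gives $\partial_h\sigma\cdot\partial_h\xi\geq2c|h|^2$. Thus $\xi$ is an immersion and has a smooth local left inverse $\pi$. Set
\[
 G(\zeta)=e(\pi(\zeta))+\sigma(\pi(\zeta))\cdot\bigl(\zeta-\xi(\pi(\zeta))\bigr)+M\bigl|\zeta-\xi(\pi(\zeta))\bigr|^2.
\]
Then $G\circ\xi=e$, and the identity $\partial_he=\sigma\cdot\partial_h\xi$ yields $DG\circ\xi=\sigma$. Differentiating once more, we get $D^2G[\partial_h\xi,\partial_h\xi]=\partial_h\sigma\cdot\partial_h\xi>0$ for $h\neq0$. The Hessian of the last term of $G$ at $\xi(a_0)$ is $2M|(\mathrm{id}-D\xi\,D\pi)\,\cdot\,|^2$, and its kernel is the range of $D\xi(a_0)$. We conclude by Lemma \ref{lem:finsler}.
\end{proof}

\subsection{Convex Extension}

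\begin{theorem}\label{thm:fit}
Let $\D\subset Y\times Y\times\R$ be compact and non-empty. Assume the following.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} $E(z,z')>0$ for all $z\neq z'$ in $\D$.
\item\label{H2} For each $(\xi,\sigma,e)\in\D$ there is a smooth function $G$ near $\xi$, with $D^2G(\xi)$ positive definite, such that $G(\xi')=e'$ and $DG(\xi')=\sigma'$ for all $(\xi',\sigma',e')\in\D$ with $\xi'$ near $\xi$.
\end{enumerate}
Then there is $F\in C^\infty(Y)$ satisfying \eqref{eq:regular} such that $F(\xi)=e$ and $DF(\xi)=\sigma$ for all $(\xi,\sigma,e)\in\D$.
\end{theorem}

\begin{proof}
\textbf{Step 1: Gluing the local models.} Let $K$ be the compact set of strains in $\D$. Cover $K$ by finitely many open sets on which models $G_j$ as in \ref{H2} fit the data and have positive definite Hessians. Let $\chi_j\geq0$ be subordinate cut-off functions with $\sum\chi_j=1$ near $K$, and put $G=\sum\chi_jG_j$. At a point of $K$, all models defined there have the same value and gradient. Hence $G$ fits the data, and $D^2G=\sum\chi_jD^2G_j$ is positive definite on $K$.

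\noindent\textbf{Step 2: Supporting paraboloids.} We claim that there are $c>0$ and a compact neighbourhood $W$ of $K$ with
\begin{equation}\label{eq:paraboloid}
 G(\xi')\geq G(\xi)+DG(\xi)\cdot(\xi'-\xi)+c|\xi'-\xi|^2,\qquad\xi,\xi'\in W.
\end{equation}
Choose $c,\rho>0$ with $D^2G\geq2c$ on the $2\rho$-neighbourhood of $K$. Taylor's formula gives \eqref{eq:paraboloid} for $|\xi-\xi'|\leq\rho$, provided $W$ lies in the $\rho$-neighbourhood of $K$. By \ref{H1} and compactness, $G(\xi')-G(\xi)-DG(\xi)\cdot(\xi'-\xi)$ has a positive lower bound on the pairs in $K$ with $|\xi-\xi'|\geq\rho/2$. By continuity the same holds for the pairs in $W$ with $|\xi-\xi'|\geq\rho$, if $W$ is small enough. Decreasing $c$ proves the claim.

\noindent\textbf{Step 3: Extension and smoothing.} For $\xi'\in Y$ let $H(\xi')$ be the maximum over $\xi\in W$ of the right-hand side of \eqref{eq:paraboloid}. Then $H=G$ on $W$, and $H-c|\cdot|^2$ is convex and globally Lipschitz. Hence each mollification $H_t$ has a bounded Hessian with $D^2H_t\geq2c$. Let $\chi$ be a cut-off function supported in the interior of $W$ and equal to $1$ near $K$. Since $\chi(G-H_t)\to0$ in $C^2$ as $t\to0$, the function $F=H_t+\chi(G-H_t)$ has the required properties for small $t$.
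\end{proof}

\section{The Building Blocks}\label{sec:blocks}

\subsection{A Block That Vanishes Inside a Ball}

The first block serves as a label that tells different copies apart. It has to fade out while solving a smooth convex system. The following notion expresses this.

\begin{definition}\label{def:elliptic}
Let $Q$ be a null Lagrangian on $\R^{k\times d}$. A map $w\in C^\infty(\R^d;\R^k)$ is \emph{$Q$-elliptic at $a$} if there is a smooth family of linear maps $\Lop(x)$ from $\R^{k\times d}$ to a Euclidean space, defined for $x$ near $a$, such that $\Lop(x)Dw(x)=0$ and $Q$ is positive definite on $\ker\Lop(a)$.
\end{definition}

\begin{remark}\label{rem:elliptic}
\begin{enumerate}[label=(\roman*)]
\item If $w$ is $Q$-elliptic at $a$, then $Q(Dw(a))>0$ unless $Dw(a)=0$.
\item By Lemma \ref{lem:finsler}, the set of points at which $w$ is $Q$-elliptic is open. It contains the complement of $\spt w$, where we may take $\Lop=\mathrm{id}$.
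\item The notion is preserved under rotations of $\R^d$, with $Q$ transformed accordingly, and under direct sums of maps and of null Lagrangians.
\end{enumerate}
\end{remark}

\begin{proposition}[Smooth branching]\label{prop:label}
There are $k\in\N$, a null Lagrangian $Q$ on $\R^{k\times d}$, radii $1<t_1<t_2<t_3<\frac32$ and a map $w_0\in C^\infty(\R^d;\R^k)$ such that
\begin{enumerate}[label=(\roman*)]
\item $\spt w_0\subset\{1\leq|x|\leq\frac32\}$;
\item $w_0$ is $Q$-elliptic at every point of $B_{t_3}$;
\item $Dw_0(x)\neq0$ for $t_1\leq|x|\leq t_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: A first-order system.} Translate the function $\phi=\phi_1+\mathrm i\phi_2$ of Theorem \ref{thm:plis} so that $e_3\in\spt\phi\subset\{x_3\geq1\}$. Regard it as a function on $\R^d$ that is independent of $x_4,\dots,x_d$. It is annihilated by the operator
\[
 \Pop=\overline{\Pop_0}\,\Pop_0+(\partial_4^2+\dots+\partial_d^2)^4
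\]
of order eight, where the bar conjugates the coefficients. The principal symbol of $\Pop$ is real and positive away from $0$. Let $p$ be this symbol at the point $e_3$, and choose $c>0$ with $p(y)^2>c|y|^{16}$ for $y\neq0$. By Theorem \ref{thm:reznick} there are $l\in\N$ and homogeneous polynomials $f_j$ of degree $n=l+8$ with
\begin{equation}\label{eq:sos}
 c|y|^{2n}+\sum_jf_j(y)^2-|y|^{2l}p(y)^2=0.
\end{equation}

Let $\hat w$ be the map with components
\[
 \partial^\alpha\phi_\kappa,\qquad x_1\partial^\alpha\phi_\kappa,\qquad x_2\partial^\alpha\phi_\kappa,\qquad |\alpha|<n,\quad\kappa=1,2.
\]
A \emph{jet} is a real family $J=(J^\kappa_\alpha)$ with $|\alpha|\leq n$ and $\kappa=1,2$. We write $J_<$ for its part with $|\alpha|<n$, and $J^\kappa(f)=\sum f_\alpha J_\alpha^\kappa$ for a polynomial $f=\sum f_\alpha y^\alpha$. Let $J\phi=(\partial^\alpha\phi_\kappa)$ be the jet of $\phi$. Then $D\hat w(x)=T(x)J\phi(x)$, where $T(x)J$ is the matrix with rows
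\begin{equation}\label{eq:rows}
 g^\kappa_\alpha=(J^\kappa_{\alpha+e_i})_{i=1}^d,\qquad x_1g^\kappa_\alpha+J^\kappa_\alpha e_1,\qquad x_2g^\kappa_\alpha+J^\kappa_\alpha e_2.
\end{equation}
The linear map $T(x)$ is injective and thus has a left inverse $T^+(x)$ that is smooth in $x$. The equations $\partial^\beta\Pop\phi=0$, $|\beta|=l$, take the form $A(x)J\phi(x)=0$ with a smooth family of linear maps $A(x)$. As $p$ is real,
\begin{equation}\label{eq:principal}
 A(e_3)J=0\quad\Longrightarrow\quad|J^\kappa(y^\beta p)|\leq C|J_<|\quad\text{for }|\beta|=l,\ \kappa=1,2.
\end{equation}
Define $\Lop(x)\zeta=\bigl(\zeta-T(x)T^+(x)\zeta,\ A(x)T^+(x)\zeta\bigr)$. Then $\Lop(x)D\hat w(x)=0$ and $\ker\Lop(x)=T(x)\ker A(x)$.

\smallskip
\noindent\textbf{Step 2: The null Lagrangian.} Using multinomial coefficients, set
\[
 q^\kappa(J)=c\sum_{|\alpha|=n}\binom n\alpha(J^\kappa_\alpha)^2+\sum_jJ^\kappa(f_j)^2-\sum_{|\beta|=l}\binom l\beta J^\kappa(y^\beta p)^2.
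\]
By \eqref{eq:sos}, this form vanishes whenever $J^\kappa_\alpha=y^\alpha$ for some $y\in\R^d$. Comparing coefficients, we see that it is a linear combination of terms $J^\kappa_\alpha J^\kappa_{\alpha'}-J^\kappa_\beta J^\kappa_{\beta'}$, with multi-indices of length $n$ and $\alpha+\alpha'=\beta+\beta'$. One can pass from $(\alpha,\alpha')$ to $(\beta,\beta')$ by exchanging one index at a time. So each such term is a sum of expressions
\[
 J^\kappa_{\gamma+e_i}J^\kappa_{\gamma'+e_j}-J^\kappa_{\gamma+e_j}J^\kappa_{\gamma'+e_i},\qquad|\gamma|=|\gamma'|=n-1,
\]
and these are minors of the rows $g^\kappa_\gamma,g^\kappa_{\gamma'}$. Moreover, at $x=e_3$ the last two rows in \eqref{eq:rows} have the minor $(J_\alpha^\kappa)^2$. For every $M$ we therefore find a null Lagrangian $\hat Q$ with
\[
 \hat Q(T(e_3)J)=q^1(J)+q^2(J)+M|J_<|^2.
\]
By \eqref{eq:principal}, the right-hand side is positive definite on $\ker A(e_3)$ for large $M$. Thus $\hat w$ is $\hat Q$-elliptic at $e_3$.

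\smallskip
\noindent\textbf{Step 3: Covering a sphere.} The set $\{x_3\geq1\}\cap B_t$ shrinks to $e_3$ as $t\downarrow1$. By Remark \ref{rem:elliptic}(ii), there is $t_3\in(1,\frac32)$ such that $\hat w$ is $\hat Q$-elliptic on all of $B_{t_3}$. As $e_3\in\spt\phi$, there is a point $x_*$ with $1<|x_*|<t_3$ and $\phi(x_*)\neq0$. Since $T$ is injective, $D\hat w\neq0$ in a neighbourhood of $x_*$. Finitely many rotations of this neighbourhood cover the sphere of radius $|x_*|$, and hence a shell $\{t_1\leq|x|\leq t_2\}$ with $1<t_1<t_2<t_3$. Let $w_0$ be the direct sum of the corresponding rotations of $\hat w$, multiplied by a function in $C_c^\infty(B_{3/2})$ that equals $1$ on $B_{t_3}$. Remark \ref{rem:elliptic}(iii) provides $Q$.
\end{proof}

\subsection{A Block with a Small and Distant Deficit}

With the radii of Proposition \ref{prop:label}, put
\[
 V=\{|x|\leq3,\ \varrho(x)\geq t_2\},\qquad O=\{x\in\Gamma\colon\varrho(x)>t_1\}.
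\]
Then $U\subset V\subset O$, where $V$ is compact and $O$ is open. For $\Lambda\geq1$ we write $\mu(h)=\min\{1,\Lambda^2|h|^2\}$.

\begin{proposition}[Transport of the deficit]\label{prop:transport}
There is $C_0>0$ with the following property. Let $R\geq8$ and $\eta>0$, and let $\Lambda$ be sufficiently large. Then there exist $m_0\in\N$ and fields
\[
 v_0\in C_c^\infty(O\cap B_{2R};\R^{m_0}),\qquad\tau_0\in C_c^\infty(O\cap B_{2R};\R^{m_0\times d}),\qquad\Div\tau_0=0,
\]
such that $\Delta(a,b)=\tau_0(a)\cdot(Dv_0(a)-Dv_0(b))$ satisfies
\begin{equation}\label{eq:block}
 \Delta(a,b)\geq\bigl(1_V(a)-C_0R^{-d}\,1_{\{|a|\geq R\}}-\eta\bigr)\,\mu(b-a),\qquad a,b\in\R^d.
\end{equation}
\end{proposition}

\begin{proof}
For a smooth field $\Psi(a,b)$ of skew-symmetric $d\times d$ matrices, define
\[
 K_\Psi(a,b)=\sum_{i,j}\partial_{b_i}\partial_{a_j}\Psi_{ij}(a,b),\qquad\Delta_\Psi(a,b)=K_\Psi(a,a)-K_\Psi(a,b).
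\]
We say that $\Psi$ has \emph{finite rank} if $\Psi(a,b)=\sum_{\alpha=1}^{m_0}\psi^\alpha(a)v_0^\alpha(b)$ with skew-symmetric $\psi^\alpha$ and scalar $v_0^\alpha$, all of class $C_c^\infty(O\cap B_{2R})$. In that case $(\tau_0)_{\alpha i}=\sum_j\partial_j\psi^\alpha_{ij}$ is divergence-free and $\Delta_\Psi=\Delta$. We first prove the estimate for a general $\Psi$ and then reduce to finite rank.

\smallskip
\noindent\textbf{Step 1: Sources and rays.} Consider the pairs $(a,\nu)\in B_4\times\Sph$ such that $|\nu'|<|\nu_1|$ and the ray $a+[0,\infty)\nu$ lies in $O$. They form an open set. For $a\in V$ this set contains $(a,\nu)$, where $\nu=\pm e_1$ and $\nu_1a_1\geq0$, because along that ray $x'$ is constant and $\varrho$ does not decrease. Hence there is a smooth function $q\geq0$, compactly supported in this set, with $q(a,\cdot)\not\equiv0$ for all $a\in V$.

Let $\Pi_\nu$ be the orthogonal projection onto $\nu^\perp$, and let $g_\nu(h)=\exp(-|\Pi_\nu h|^2)$. For $h\neq0$,
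\begin{equation}\label{eq:gauss}
 \tfrac12\min\{1,|h|^2\}\,\frac{|\Pi_\nu h|^2}{|h|^2}\leq1-g_\nu(h)\leq\min\{1,|h|^2\}.
\end{equation}
The function $(a,h)\mapsto\int q(a,\nu)|\Pi_\nu h|^2\dd\nu$ is continuous and positive on $V\times\Sph$. After multiplying $q$ by a constant, we thus have
\begin{equation}\label{eq:source}
 \int_{\Sph}q(a,\nu)\bigl(1-g_\nu(h)\bigr)\dd\nu\geq1_V(a)\min\{1,|h|^2\},\qquad a,h\in\R^d.
\end{equation}
Fix $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$ and set
\[
 \beta(a,\nu)=\chi(a/R)\int_0^\infty q(a-t\nu,\nu)\dd t.
\]
This function is smooth and vanishes for $a$ outside a compact set $Z\subset O\cap B_{2R}$. It satisfies
\[
 \nu\cdot\nabla_a\beta=q+q_R,\qquad q_R(a,\nu)=R^{-1}\,\nu\cdot(\nabla\chi)(a/R)\int_0^\infty q(a-t\nu,\nu)\dd t.
\]
We have $|q_R|\leq C/R$. Moreover, $q_R(a,\nu)\neq0$ requires that $|a|\geq R$ and that $a-[0,\infty)\nu$ meets $B_4$. For given $a$, the set of such $\nu$ has measure at most $CR^{1-d}$. Therefore
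\begin{equation}\label{eq:tail}
 \int_{\Sph}|q_R(a,\nu)|\dd\nu\leq C_0R^{-d}\,1_{\{|a|\geq R\}},
\end{equation}
with $C_0$ independent of $R$.

\smallskip
\noindent\textbf{Step 2: A potential.} The vector field
\[
 X(a,h)=\int_{\Sph}\nu\,\beta(a,\nu)\,g_\nu(\Lambda h)\dd\nu
\]
is divergence-free in $h$, since $\nu\cdot\nabla g_\nu=0$. Its divergence in $a$ is $K(a,h)=\int(q+q_R)(a,\nu)\,g_\nu(\Lambda h)\dd\nu$. By \eqref{eq:gauss}--\eqref{eq:tail},
\begin{equation}\label{eq:ideal}
 K(a,0)-K(a,h)\geq\bigl(1_V(a)-C_0R^{-d}\,1_{\{|a|\geq R\}}\bigr)\mu(h).
\end{equation}
Define the skew-symmetric field
\[
 \Phi_{ij}(a,h)=\int_0^1t^{d-2}\bigl(h_iX_j(a,th)-h_jX_i(a,th)\bigr)\dd t.
\]
As $\Div_hX=0$, we have $\sum_i\partial_{h_i}\Phi_{ij}=\int_0^1\frac{\mathrm d}{\mathrm dt}\bigl(t^{d-1}X_j(a,th)\bigr)\dd t=X_j$.

Choose $\rho>0$ with $Z+\overline B_{2\rho}\subset O\cap B_{2R}$, and let
\[
 \Psi(a,b)=\chi\bigl((b-a)/\rho\bigr)\,\Phi(a,b-a).
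\]
Then $\Psi$ is compactly supported in $(O\cap B_{2R})^2$. In $K_\Psi$ the terms with two $h$-derivatives cancel by skew-symmetry, so that
\[
 K_\Psi(a,a+h)=\chi(h/\rho)K(a,h)+\rho^{-1}\sum_{i,j}(\partial_i\chi)(h/\rho)\,\partial_{a_j}\Phi_{ij}(a,h).
\]
This equals $K(a,h)$ for $|h|\leq\rho$. To treat $|h|\geq\rho$, note that $\int g_\nu(h)\dd\nu=\gamma(|h|)$ with a bounded function $\gamma$ that decreases to $0$. Thus $|D_aX(a,h)|\leq C\gamma(\Lambda|h|)$ with $C$ independent of $\Lambda$, and
\[
 \sup_{a,h}|K_\Psi(a,a+h)-K(a,h)|\leq C\gamma(\Lambda\rho)+C\int_0^1\gamma(t\Lambda\rho)\dd t\longrightarrow0\qquad\text{as }\Lambda\to\infty.
\]
If $\Lambda\rho\geq1$, then $\mu(h)=1$ for $|h|\geq\rho$. By \eqref{eq:ideal}, for all large $\Lambda$ the function $\Delta_\Psi$ satisfies \eqref{eq:block} with $\eta/2$ in place of $\eta$.

\smallskip
\noindent\textbf{Step 3: Reduction to finite rank.} Fix such a $\Lambda$. Approximate $\Psi$ by skew-symmetric polynomials and multiply by fixed cut-off functions in $a$ and in $b$. This gives fields $\Psi_n$ of finite rank with $\Psi_n\to\Psi$ in $C^7$. All of them, and $\Psi$, are supported in $Z'\times Z'$ for one compact set $Z'\subset O\cap B_{2R}$. Let $\vartheta\in C_c^\infty(O\cap B_{2R})$ equal $1$ near $Z'$, and put
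\[
 \tilde\Psi_n(a,b)=\Psi_n(a,b)+\vartheta(b)\sum_{|\alpha|\leq3}\frac{(b-a)^\alpha}{\alpha!}\,\bigl(\partial_b^\alpha(\Psi-\Psi_n)\bigr)(a,a).
\]
These fields have finite rank and converge to $\Psi$ in $C^4$. Moreover, all derivatives of $\Psi-\tilde\Psi_n$ of order at most three vanish on the diagonal. Hence $b\mapsto K_{\Psi-\tilde\Psi_n}(a,b)$ has a critical point at $b=a$, and
\[
 |\Delta_\Psi(a,b)-\Delta_{\tilde\Psi_n}(a,b)|\leq C\|\Psi-\tilde\Psi_n\|_{C^4}\min\{1,|b-a|^2\}\leq\tfrac\eta2\,\mu(b-a)
\]
for large $n$. This completes the proof.
\end{proof}

\section{The Self-Similar Data Set}\label{sec:data}

\subsection{Choice of Parameters and Definition of the Fields}

Let $w_0,Q,t_1,t_2,t_3$ be given by Proposition \ref{prop:label}, and put $\delta=\min\{r/2,t_3-t_2\}$. Choose $\varepsilon>0$ such that
\begin{equation}\label{eq:eps}
 \varepsilon\,\bigl|Q\bigl(Dw_0(b)-Dw_0(a)\bigr)\bigr|\leq\tfrac18\min\{1,|b-a|^2\},\qquad a,b\in\R^d.
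\end{equation}
In particular $\varepsilon|Q(Dw_0)|\leq\frac18$. For $R\geq8$ let $\ell$ be the largest integer with $r^{-\ell}\leq4R/r$. As there are $N^j=r^{-sj}$ words of length $j$,
\[
 \Theta:=\sum_{|\bk|\leq\ell}r^{-2|\bk|}\leq2\,(4R/r)^{s+2}.
\]
Since $s+2<d$, we can fix first $R$ and then $\eta>0$ such that
\begin{equation}\label{eq:parameters}
 C_0R^{-d}\,\Theta\leq\tfrac18,\qquad\eta\,\Theta\leq\tfrac1{16},\qquad\eta\leq\tfrac\varepsilon2\min_{t_1\leq|a|\leq t_2}Q(Dw_0(a)).
\end{equation}
The minimum is positive by Proposition \ref{prop:label} and Remark \ref{rem:elliptic}(i). Note that $\eta\leq\frac1{16}$, because $\Theta\geq1$. Finally, let $v_0,\tau_0$ be given by Proposition \ref{prop:transport} with some $\Lambda\geq1/\delta$.

Set $L=\ell+2$. The \emph{colour} $c(\bi)$ of a word with $|\bi|\geq L$ is the pair consisting of $|\bi|$ modulo $L$ and the last $L$ letters of $\bi$. The set $I$ of colours is finite. We take $\R^m=(\R^{m_0})^I\times(\R^k)^I$. For a vector or matrix $\zeta$, we write $[\zeta]_c$ for the family indexed by $I$ whose $c$-th entry is $\zeta$ and whose other entries vanish. Define
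\begin{equation}\label{eq:fields}
\begin{aligned}
 v&=\sum_{|\bj|\geq L}r^{|\bj|}\bigl[v_0\circ S_\bj^{-1}\bigr]_{c(\bj)},\qquad\tau=\sum_{|\bj|\geq L}\bigl[\tau_0\circ S_\bj^{-1}\bigr]_{c(\bj)},\\
 w&=\sum_{|\bj|>L}r^{|\bj|}\bigl[w_0\circ S_\bj^{-1}\bigr]_{c(\bj^-)}.
\end{aligned}
\end{equation}
Observe that $w$ records the colour of the parent. With the null Lagrangian $\mathbf Q((\zeta_c)_{c\in I})=\sum_cQ(\zeta_c)$, we set
\[
 u=(v,w),\qquad\sigma=\bigl(\tau,\varepsilon D\mathbf Q(Dw)\bigr),\qquad e=\varepsilon\mathbf Q(Dw),\qquad z=(Du,\sigma,e).
\]
The data set is
\[
 \D=\{z(x)\colon x\in\Omega^*\},\qquad\Omega^*=\bigcup_{|\bi|\geq L+2}S_\bi(P).
\]
The next lemma shows that these objects are well defined.

\begin{lemma}\label{lem:formula}
Let $|\bi|>L$ and let $i$ be the last letter of $\bi$. On $S_\bi(U)$, only the words $\bi^-$ and $\bi\bk$ with $|\bk|\leq\ell$ contribute to \eqref{eq:fields}, and they have pairwise different colours. For $a\in U$,
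\begin{equation}\label{eq:formula}
\begin{aligned}
 Dv(S_\bi a)&=[Dv_0(S_ia)]_{c(\bi^-)}+\sum_{|\bk|\leq\ell}[Dv_0(S_\bk^{-1}a)]_{c(\bi\bk)},\\
 \tau(S_\bi a)&=[\tau_0(S_ia)]_{c(\bi^-)}+\sum_{|\bk|\leq\ell}[\tau_0(S_\bk^{-1}a)]_{c(\bi\bk)},\\
 Dw(S_\bi a)&=[Dw_0(a)]_{c(\bi^-)}.
\end{aligned}
\end{equation}
Moreover, the following is true.
\begin{enumerate}[label=(\roman*)]
\item The sums over $\bk$ depend on $\bi$ only through $c(\bi)$.
\item $Dv_0(S_ia)$ and $\tau_0(S_ia)$ vanish for $|a|\leq t_1$.
\item The smooth map $z\circ S_\bi$ on $U$ depends only on $c(\bi)$ and $c(\bi^-)$. In particular, $\D$ is compact.
\end{enumerate}
\end{lemma}

\begin{proof}
The fields $v_0$ and $\tau_0$ are supported in $\Gamma\cap\{\varrho>t_1\}\cap B_{2R}$. By Lemma \ref{lem:geometry}, a word $\bj$ can contribute to $v$ or $\tau$ only if $\bj=\bi^-$, or if $\bj=\bi\bk$ with $\frac12r^{1-|\bk|}<2R$. The latter implies $|\bk|\leq\ell$. The same lemma and Proposition \ref{prop:label}(i) show that only $\bj=\bi$ contributes to $w$. This proves \eqref{eq:formula}.

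The lengths of the listed words range over $L$ consecutive integers, and two listed words of equal length differ within their last $\ell$ letters. So their colours are different. Statements (i) and (iii) hold because $c(\bi)$ determines $i$ and all $c(\bi\bk)$. Statement (ii) follows from $\varrho(S_ia)=|a|$.
\end{proof}

\subsection{Positivity of the Gap}

Since $\mathbf Q$ is quadratic,
\begin{equation}\label{eq:gap}
 E(z(x),z(y))=\tau(x)\cdot\bigl(Dv(x)-Dv(y)\bigr)+\varepsilon\mathbf Q\bigl(Dw(y)-Dw(x)\bigr).
\end{equation}
We first compare points in the same copy of $U$.

\begin{lemma}\label{lem:same}
For $a,b\in U$ and $|\bi|>L$ we have
\begin{align}
 \sum_{|\bk|\leq\ell}\Delta(S_\bk^{-1}a,S_\bk^{-1}b)&\geq\tfrac{13}{16}\,\mu(b-a),\label{eq:desc}\\
 \tau(S_\bi a)\cdot\bigl(Dv(S_\bi a)-Dv(S_\bi b)\bigr)&\geq\tfrac34\,\mu(b-a),\label{eq:vonly}\\
 E\bigl(z(S_\bi a),z(S_\bi b)\bigr)&\geq\tfrac12\,\mu(b-a).\label{eq:full}
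\end{align}
\end{lemma}

\begin{proof}
We apply \eqref{eq:block} to each term in \eqref{eq:desc}, using $a\in V$ for the empty word. Since $\mu(r^{-|\bk|}h)\leq r^{-2|\bk|}\mu(h)$, the sum is at least $\bigl(1-(C_0R^{-d}+\eta)\Theta\bigr)\mu(b-a)$. Now \eqref{eq:parameters} gives \eqref{eq:desc}. By Lemma \ref{lem:formula}, the left-hand side of \eqref{eq:vonly} is this sum plus $\Delta(S_ia,S_ib)$. As $|S_ia|<1$, the extra term is at least $-\eta\mu(b-a)$. Finally, \eqref{eq:full} follows from \eqref{eq:gap}, \eqref{eq:vonly} and \eqref{eq:eps}.
\end{proof}

To compare different copies we introduce
\[
 \theta(a)=\begin{cases}\frac\varepsilon2Q(Dw_0(a)),&|a|<t_2,\\ \frac12,&|a|\geq t_2.\end{cases}
\]
By Proposition \ref{prop:label} and Remark \ref{rem:elliptic}(i), we have $\theta\geq0$ and
\begin{equation}\label{eq:branch}
 \theta(a)=0\quad\Longrightarrow\quad|a|<t_1\ \text{ and }\ Dw_0(a)=0.
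\end{equation}

\begin{proposition}\label{prop:gap}
Let $x=S_\bi(a)$ with $a\in P$ and $|\bi|\geq L+2$, and let $y\in\Omega^*$. Then $E(z(x),z(y))\geq\frac12$, or else $y=S_\bj(b)$ with
\begin{equation}\label{eq:match}
 |\bj|>L,\qquad c(\bj)=c(\bi),\qquad|b-a|<\delta.
\end{equation}
In the second case $b\in U$, and the following holds.
\begin{enumerate}[label=(\roman*)]
\item If $c(\bj^-)=c(\bi^-)$, then $z(y)=z(S_\bi b)$ and $E(z(x),z(y))\geq\frac12\mu(b-a)$.
\item If $c(\bj^-)\neq c(\bi^-)$, then $E(z(x),z(y))\geq\frac12\mu(b-a)+\theta(a)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a point $b_\infty$ with $|b_\infty|\geq2R+1$, so that $Dv_0(b_\infty)=0$.

\smallskip
\noindent\textbf{Step 1: There is no representation \eqref{eq:match}.} We apply Lemma \ref{lem:formula} at $y$. It shows that the $c$-th entry of $Dv(y)$ equals $Dv_0(b_c)$, where either $b_c=b_\infty$, or $b_c=S_\bj^{-1}(y)$ for a word of colour $c$ with $|\bj|>L$. By assumption $|b_{c(\bi)}-a|\geq\delta$, whence $\mu(b_{c(\bi)}-a)=1$. Using \eqref{eq:block} and $\mu\leq1$, we obtain
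\begin{align*}
 \tau(x)\cdot\bigl(Dv(x)-Dv(y)\bigr)&=\Delta(S_ia,b_{c(\bi^-)})+\sum_{|\bk|\leq\ell}\Delta(S_\bk^{-1}a,b_{c(\bi\bk)})\\
 &\geq1-\eta-(C_0R^{-d}+\eta)\Theta\geq\tfrac34.
\end{align*}
Each of $Dw(x)$ and $Dw(y)$ has at most one non-zero entry, which is a value of $Dw_0$. By \eqref{eq:eps}, the last term in \eqref{eq:gap} is therefore at least $-\frac14$. Hence $E(z(x),z(y))\geq\frac12$.

\smallskip
\noindent\textbf{Step 2: The parents have the same colour.} Assume \eqref{eq:match}. Then $b\in U$, because $\delta\leq r/2$. Statement (i) follows from Lemma \ref{lem:formula}(iii) and \eqref{eq:full}.

\smallskip
\noindent\textbf{Step 3: The parents have different colours.} In this case the colours $c(\bi^-)$, $c(\bj^-)$ and $c(\bi\bk)=c(\bj\bk)$, $|\bk|\leq\ell$, are pairwise different. Thus \eqref{eq:formula}, \eqref{eq:gap} and \eqref{eq:desc} yield
\[
 E(z(x),z(y))\geq\tfrac{13}{16}\mu(b-a)+E',\qquad E'=\Delta(S_ia,b_\infty)+\varepsilon Q(Dw_0(a))+\varepsilon Q(Dw_0(b)).
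\]
It remains to show that $E'\geq\theta(a)$. If $|a|\geq t_2$, then $S_ia\in V$ by \eqref{eq:nested}, and $E'\geq1-\eta-\frac14\geq\frac12$. If $|a|<t_2$, then $|b|<t_3$, so that $Q(Dw_0(b))\geq0$. For $|a|\leq t_1$ we have $\Delta(S_ia,b_\infty)=0$ by Lemma \ref{lem:formula}(ii). For $t_1<|a|<t_2$ we have $\Delta(S_ia,b_\infty)\geq-\eta\geq-\frac\varepsilon2Q(Dw_0(a))$ by \eqref{eq:parameters}. In both cases $E'\geq\theta(a)$.
\end{proof}

\section{Consistency of the Data with a Regular Integrand}\label{sec:consistency}

\subsection{Existence of the Law}

\begin{proposition}\label{prop:consistent}
The data set $\D$ satisfies \ref{H1} and \ref{H2}.
\end{proposition}

\begin{proof}
Fix $x=S_\bi(a)$ with $a\in P$ and $|\bi|\geq L+2$.

\smallskip
\noindent\textbf{Step 1: Proof of \ref{H1}.} Suppose that $E(z(x),z(y))\leq0$ for some $y\in\Omega^*$. By Proposition \ref{prop:gap}, \eqref{eq:match} holds with $b=a$. In case (i) we get $z(y)=z(x)$. In case (ii) we get $\theta(a)=0$. By \eqref{eq:branch} and Lemma \ref{lem:formula}(ii), all terms in \eqref{eq:formula} that carry the colour of the parent then vanish, both at $x$ and at $y$. So again $z(y)=z(x)$.

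\smallskip
\noindent\textbf{Step 2: Nearby strains.} By \eqref{eq:gap}, we have $E(z(x),z(y))\leq C|Du(y)-Du(x)|$ for $y\in\Omega^*$. Hence, if $Du(y)$ is close enough to $Du(x)$, Proposition \ref{prop:gap} shows that \eqref{eq:match} holds with $b$ as close to $a$ as we wish. If $\theta(a)>0$, it also shows that we are in case (i).

\smallskip
\noindent\textbf{Step 3: Proof of \ref{H2} if $\theta(a)>0$.} By Step 2, all data points with strain near $Du(x)$ have the form $z(S_\bi b)$ with $b$ near $a$. In view of \eqref{eq:full}, Lemma \ref{lem:local} applies to $z\circ S_\bi$ and gives the local model.

\smallskip
\noindent\textbf{Step 4: Proof of \ref{H2} if $\theta(a)=0$.} By \eqref{eq:branch}, we have $|a|<t_1$ and $Dw(x)=0$. Step 2 and Lemma \ref{lem:formula}(i), (ii) show that every $y\in\Omega^*$ with $Du(y)$ near $Du(x)$ satisfies
\begin{equation}\label{eq:sheets}
 Dv(y)=Dv(S_\bi b),\qquad\tau(y)=\tau(S_\bi b),\qquad Dw(y)=[Dw_0(b)]_c
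\end{equation}
for some $b$ near $a$ and some colour $c$. By \eqref{eq:vonly}, Lemma \ref{lem:local} applies to $b\mapsto(Dv(S_\bi b),\tau(S_\bi b),0)$. Let $G_0$ and $\pi$ be the maps it provides near $Dv(x)$. Let $\Lop$ be given by Definition \ref{def:elliptic} for $w_0$ at $a$. For $\xi$ near $Dv(x)$ and $\zeta=(\zeta_c)_{c\in I}$, define
\[
 G(\xi,\zeta)=G_0(\xi)+\varepsilon\mathbf Q(\zeta)+M\sum_{c\in I}\bigl|\Lop(\pi(\xi))\zeta_c\bigr|^2.
\]
At the points \eqref{eq:sheets} we have $\pi(\xi)=b$ and $\Lop(b)\zeta_c=0$ for every $c$. So the last sum vanishes there together with its gradient. Consequently $G(Du(y))=e(y)$ and $DG(Du(y))=\sigma(y)$.

At $Du(x)=(Dv(x),0)$ the Hessian of $G$ is block diagonal. Its blocks are $D^2G_0$ and copies of $2\varepsilon Q+2M|\Lop(a)\,\cdot\,|^2$. By Lemma \ref{lem:finsler}, it is positive definite for large $M$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
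By Proposition \ref{prop:consistent} and Theorem \ref{thm:fit}, there is a regular integrand $F$ with $DF(Du)=\sigma$ on $\Omega^*$. Fix a word $\bi_0$ of length $L+2$ and let $\Omega$ be the ball $S_{\bi_0}(B_2)$. By \eqref{eq:tiling} we have $\Omega\setminus\Can\subset\Omega^*$. The set $\Omega\cap\Can=S_{\bi_0}(\Can)$ is compact and has Lebesgue measure zero.

\smallskip
\noindent\textbf{Step 1: $u$ is a Lipschitz minimiser.} By Lemma \ref{lem:formula}, a bounded number of terms in \eqref{eq:fields} contribute at each point of the dense set $\Omega\setminus\Can$. The partial sums of $u$ over $|\bj|\leq n$ are smooth. They are therefore uniformly Lipschitz on $\Omega$, and the factors $r^{|\bj|}$ make them converge uniformly. Thus $u$ is Lipschitz. Likewise, the partial sums of $\tau$ are divergence-free, uniformly bounded and convergent almost everywhere, so $\Div\tau=0$ in $\Omega$. Since $\mathbf Q$ is a null Lagrangian, we conclude that
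\[
 \Div DF(Du)=\Div\sigma=0\qquad\text{in }\Omega
\]
in the sense of distributions. By convexity, $u$ is a minimiser.

\smallskip
\noindent\textbf{Step 2: The singular set.} By Lemma \ref{lem:formula}, $u$ is smooth in $\Omega\setminus\Can$. There are only finitely many different maps $Du\circ S_\bi$ on $P$ with $|\bi|>L$, and by \eqref{eq:vonly} none of them is constant. Hence the oscillation of $Du$ on $S_\bi(P)$ has a positive lower bound independent of $\bi$. Every neighbourhood of a point of $\Omega\cap\Can$ contains such a set $S_\bi(P)$. Thus $\Sing u=S_{\bi_0}(\Can)$. Rescaling $\Omega$ to the unit ball finishes the proof.
\end{proof}

\subsection{Consequences}

The example also shows that the higher integrability behind \eqref{eq:classical} cannot be made uniform in $F$. In addition, it settles the size of singular sets for quasilinear systems of the type considered in \cite{GM}.

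\begin{corollary}
Let $d\geq3$ and $0<s<d-2$, and let $u$ be the minimiser constructed above.
\begin{enumerate}[label=(\roman*)]
\item The Lipschitz map $u$ is not of class $W^2_{d-s}$ near any point of $\Sing u$.
\item There is a system $\Div(A(\mathbf u)D\mathbf u)=0$, with $A$ smooth, bounded, symmetric and uniformly positive definite, that has a bounded weak solution whose set of discontinuities has dimension $s$.
\end{enumerate}
\end{corollary}

\begin{proof}
\textbf{(i)} By \eqref{eq:vonly}, each of the finitely many maps $Du\circ S_\bi$ is injective on $P$. Hence $\int_{S_\bi(P)}|D^2u|^{d-s}\dd x\geq cr^{s|\bi|}=cN^{-|\bi|}$ for some $c>0$. The sum over all extensions of a given word diverges.

\noindent\textbf{(ii)} By difference quotients, $\mathbf u=Du$ belongs locally to $W^1_2$, and each of its columns solves $\Div(D^2F(\mathbf u)D\partial_ju)=0$.
\end{proof}

\begin{remark}
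\begin{enumerate}[label=(\roman*)]
\item The result carries over to stationary viscous fluids with anisotropic laws in high dimension. Take $d=3$ and consider the velocity field $(x,y)\mapsto(0,u(x))$ on $B_1\times\R^m\subset\R^{3+m}$. It is divergence-free and its convective term vanishes. Write the strain rate $\epsilon$ in block form, and let the viscous stress be the gradient of the smooth uniformly convex potential $F(2\epsilon_{21})+|\epsilon_{11}|^2+|\epsilon_{22}|^2$. Then the force balance holds with zero pressure and zero force, and the singular set has codimension $3-s$.
\item The number of colours grows without bound as $s\uparrow d-2$. We do not know whether \eqref{eq:classical} remains optimal for a fixed target dimension $m$, or for real-analytic integrands.
\end{enumerate}
\end{remark}

\end{document}
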